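\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vphi}{\varphi}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\bd}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercthm}{Theorem}
\newenvironment{cthm}[1]{\renewcommand\theinnercthm{#1}\innercthm}{\endinnercthm}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On finite free Fisher information in the absence of eigenvectors of a modular operator}
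\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a von Neumann algebra with a faithful normal state $\vphi$, generated by a space of operators that is invariant under the modular group. We show that if a single non-zero self-adjoint generator has a conjugate variable and a thin spectral measure, then $(M,\vphi)$ is the free product of a subalgebra with a free Araki--Woods factor. The conjugate variable is only assumed to lie in $L^2$. Generic symmetric measures are thin, as are all Ahlfors regular measures of dimension strictly between zero and one. In particular, $M$ is a full, prime factor of type $\mathrm{III}_1$ without Cartan subalgebras. The same splitting holds for stationary processes in tracial von Neumann algebras.
\end{abstract}

\maketitle

\section*{Introduction}

Given a family of operators in a non-commutative probability space, one would like to know how much of the von Neumann algebra they generate is dictated by the regularity of their joint distribution. The basic regularity condition is Voiculescu's finite free Fisher information \cite{Voi98}, which asks for conjugate variables in $L^2$. The algebras it produces share many properties with free products, and this raises the question of whether they \emph{are} free products.

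In the tracial case, Dabrowski showed that two or more variables with finite free Fisher information generate a factor without property $\Gamma$ \cite{Dab10}. Dabrowski and Ioana proved primeness for three or more variables, and absence of Cartan subalgebras when the conjugate variables are Lipschitz \cite{DI16}. Shlyakhtenko defined conjugate variables with respect to non-tracial states \cite{Shl03}. Nelson then treated finite sets of eigenoperators of the modular group, proving factoriality, determining the type, and proving fullness in type $\mathrm{III}_\lambda$, $0<\lambda<1$ \cite{Nel17}. His theorem was later used to settle the factoriality of the $q$-Araki--Woods algebras \cite{KSW23}.

The results known to us that produce an actual free product decomposition assume much more. Free monotone transport \cite{GS14,Nel15} requires analytic conjugate variables close to those of a quasi-free system. The Obata type theorem of Diez \cite{Die26} requires a curvature condition and an extremizer for the free Poincar\'e inequality. The absorption results of \cite{Shl26} exponentiate derivations whose conjugate variables are polynomials.

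In this paper we obtain a free product decomposition from conjugate variables in $L^2$ alone. We work at the opposite extreme from \cite{Nel17}, with generators whose modular spectrum is continuous. Call a finite measure $\nu$ on $\R$ \emph{thin} if it has no atoms and is singular to $\nu*\kappa$ for every non-atomic finite measure $\kappa$. Symmetric measures are generically thin, and so is every Ahlfors regular measure of dimension $0<s<1$ (\emph{cf.} Subsection \ref{thin}). A \emph{generating space} is a self-adjoint, modular-invariant space of entire elements that generates $M$. Conjugate variables are defined in Section \ref{generators}; for finite sets of eigenoperators they are those of \cite{Nel17}. All algebras have separable predual, and $\Omega$ denotes the cyclic vector of the state.

\begin{cthm}{A}
Let $M$ be a von Neumann algebra with a faithful normal state $\vphi$ and a generating space $\X$. Let $H\subset\overline{\X\Omega}$ be a non-zero closed subspace, invariant under $\Delta^{it}$ and $J$, on which $\log\Delta$ has a thin spectral measure. If a dense set of vectors in $H$ have conjugate variables, then there is a $\sigma^\vphi$-invariant von Neumann subalgebra $N\subset M$ such that
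\[
(M,\vphi)\cong (N,\vphi|_N)*(\Gamma(H),\vphi_H),
\]
where $(\Gamma(H),\vphi_H)$ is the free Araki--Woods factor of $H$. In particular, $M$ is a full, prime factor of type $\mathrm{III}_1$ and has no Cartan subalgebra.
\end{cthm}

One non-zero self-adjoint generator with a conjugate variable and a thin spectral measure is enough to provide such an $H$. The converse of Theorem A also holds, so for thin representations the existence of conjugate variables \emph{characterizes} free splitting (Corollary \ref{characterization}).

The proof applies to any state-preserving flow, and so it has content in the tracial case as well. Foia\c{s} and Str\u{a}til\u{a} showed that an ergodic stationary process with a continuous spectral measure on a Kronecker set is Gaussian \cite{FS68}. Our second result is a free counterpart to their theorem.

\begin{cthm}{B}
Let $\alpha$ be a trace-preserving flow on a tracial von Neumann algebra $(M,\tau)$. Suppose that $M$ is generated by the process $x_t=\alpha_t(x)$, where $x=x^*\neq0$ has a conjugate variable and a thin spectral measure. Then $M\cong N*L(\mathbb{F}_\infty)$, and $\alpha$ is the free product of a flow on $N$ with a free Bogoliubov flow. If $\alpha$ is weakly mixing, then $x_t=n_t+s_t$ with $n_t\in N$, where $(s_t)_{t\in\R}$ is a stationary semicircular process in $M$ that generates the second free factor.
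\end{cthm}

The idea is as follows. The free difference quotient commutes with the flow. When the spectrum is thin, the derivative of a conjugate variable has nowhere to go except the linear part of the coarse bimodule. After normalization, the conjugate variables are therefore a quasi-free family, free from the kernel of the derivation. The last step is the mechanism of the equality case of the free Cram\'er--Rao inequality \cite{Voi98} and of \cite{Die26}. Here the spectrum forces it, and no extremality is assumed. Our proof that the conjugate variables are bounded follows the dual system computations of \cite{Voi98} and \cite[Lemma 12]{Dab10}.

Thin measures are singular and have no atoms. We therefore do not settle the splitting question for eigenoperators (which includes finite tracial tuples), or for absolutely continuous spectrum.

The paper is organized as follows. Section \ref{prelim} collects facts about free Araki--Woods algebras and thin measures. Section \ref{generators} defines conjugate variables and fixes the standing hypotheses. In Section \ref{derivation} we construct a closable derivation and study its kernel. In Section \ref{polar} we show that its polar decomposition yields a bounded quasi-free family that splits off. The main theorems and their corollaries are proved in Section \ref{main}.

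\section{Preliminaries}\label{prelim}

Throughout, $M$ is a von Neumann algebra with separable predual and $\vphi$ is a faithful normal state.

\subsection{Modular theory}

We represent $M$ on $L^2(M)=L^2(M,\vphi)$, with inner product linear in the right entry. We write $S=J\Delta^{1/2}$ for the Tomita operator and $\sigma=\sigma^\vphi$ for the modular group. Recall that $S^*x'\Omega=x'^*\Omega$ for $x'\in M'$. If $a\in M$ is entire, then $\rho(a):=J\sigma_{i/2}(a)^*J\in M'$ satisfies $\rho(a)b\Omega=ba\Omega$ for all $b\in M$.

A $\sigma$-invariant von Neumann subalgebra $Q\subset M$ has a $\vphi$-preserving conditional expectation $E_Q$, implemented by the projection $e_Q$ onto $L^2(Q)=\overline{Q\Omega}$. In particular, $M\Omega\cap L^2(Q)=Q\Omega$.

\subsection{Free Araki--Woods algebras}

Let $H\subset L^2(M)$ be a closed subspace invariant under $\Delta^{it}$ and $J$. On the full Fock space of $H$ put
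\[
W(\eta)=\ell(\eta)+\ell(S\eta)^*,\qquad \eta\in H\cap\dom S,
\]
where $\ell$ is the left creation operator. These operators generate a von Neumann algebra $\Gamma(H)$, on which the vacuum state $\vphi_H$ is faithful. This is the free Araki--Woods algebra of the orthogonal representation $\Delta^{it}$ on the $J$-fixed vectors of $H$ \cite{Shl97}. It is diffuse when $H\neq0$, and it is $L(\mathbb{F}_{\dim H})$ when $\Delta=1$ on $H$. Orthogonal direct sums correspond to free products.

We will recognize free products through the following form of the Wick formula.

\begin{lem}\label{recognition}
Let $N\subset M$ be a $\sigma$-invariant von Neumann subalgebra, and let $s\colon H\cap\dom S\to M$ be linear with $s(\eta)^*=s(S\eta)$. For a word $w=n_0s(\eta_1)n_1\cdots s(\eta_k)n_k$ with $k\geq0$ and $n_i\in N$, write $w=w_j's(\eta_j)w_j''$ for the splitting at the $j$-th letter $s(\eta_j)$. Suppose that
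\begin{equation}\label{wick}
\vphi(s(\eta)^*w)=\sum_{j=1}^k\vphi(w_j')\ip{\eta}{\eta_j}\vphi(w_j'')
\end{equation}
for all such $w$ and all $\eta\in H\cap\dom S$. Then $n\mapsto n$, $W(\eta)\mapsto s(\eta)$ extends to a state-preserving isomorphism of $(N,\vphi|_N)*(\Gamma(H),\vphi_H)$ onto the von Neumann algebra generated by $N$ and the $s(\eta)$.
\end{lem}

\begin{proof}
The operators $W(\eta)$ satisfy (\ref{wick}) in the free product, because their only non-zero free cumulants are of order two. If the $n_i$ are entire and $k\geq1$, the KMS condition gives
\[
\vphi(w)=\vphi\big(s(S\eta_1)^*\,n_1s(\eta_2)\cdots s(\eta_k)n_k\sigma_{-i}(n_0)\big),
\]
and the same holds in the free product. So (\ref{wick}) expresses $\vphi(w)$ through words with fewer letters $s(\eta_j)$. By induction, the two states agree on all words with entire coefficients. These words span weakly dense $*$-subalgebras and both states are faithful, so the claim follows.
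\end{proof}

\subsection{Thin measures}\label{thin}

\begin{defi}
A finite Borel measure $\nu$ on $\R$ is \emph{thin} if it has no atoms and $\nu\perp\nu*\kappa$ for every non-atomic finite Borel measure $\kappa$.
\end{defi}

Thinness passes to absolutely continuous measures, so it is a property of the measure class. It is weaker than the convolution singularity property used in ergodic theory (\emph{cf.} \cite{LPR11}), which asks for singularity to every convolution of two non-atomic measures. We write $\mathcal{H}^s$ for Hausdorff measure.

\begin{lem}\label{criteria}
A non-atomic finite measure $\nu$ is thin in each of the following cases.
\begin{enumerate}
\item[(i)] $\nu$ is concentrated on a Borel set $E$ such that $\nu(E-a)=0$ for all but countably many $a\in\R$.
\item[(ii)] $\nu\ll\mathcal{H}^s|_E$ for a Borel set $E$ with $\mathcal{H}^s(E)<\infty$ which, for some $L$, contains no arithmetic progression of length $L$.
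\item[(iii)] There are $t_k\in\R$ with $e^{it_k\omega}\to e^{i\omega^3}$ for $\nu$-almost every $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i) we have $(\nu*\kappa)(E)=\int\nu(E-a)\,d\kappa(a)=0$ for every non-atomic $\kappa$. We reduce the other two cases to this one. Put $F_a=E\cap(E-a)$.

For (ii), suppose that uncountably many $a$ satisfy $\mathcal{H}^s(F_a)>c$ for some $c>0$. Both $F_a$ and $F_a+a$ lie in $E$, and the measure algebra of $\mathcal{H}^s|_E$ is separable. So two such points $a\neq b$ satisfy
\[
\mathcal{H}^s(F_a\triangle F_b)+\mathcal{H}^s\big((F_a+a)\triangle(F_b+b)\big)<c/L.
\]
Let $d=a-b$. Translation invariance gives $\mathcal{H}^s(F_a\triangle(F_a+d))<c/L$. Hence $\bigcap_{j=0}^{L-1}(F_a-jd)$ has positive measure, and $E$ contains a progression of length $L$, a contradiction.

For (iii), let $E$ be the set on which the convergence holds. If $\omega\in F_a$, then $e^{it_ka}\to e^{i(3a\omega^2+3a^2\omega+a^3)}$. The right-hand side is thus constant on $F_a$, which forces $F_a$ to be countable when $a\neq0$.
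\end{proof}

\begin{ex}
Suppose $\nu$ is compactly supported and Ahlfors regular of dimension $0<s<1$. That is, intervals of radius $r\leq\operatorname{diam}E$ centered on $E=\operatorname{supp}\nu$ have measure between $r^s/C$ and $Cr^s$. Then $\nu$ is equivalent to $\mathcal{H}^s|_E$. A progression of length $L$ and gap $d$ in $E$ gives $L(d/2)^s/C\leq C(Ld)^s$, which bounds $L$. So $\nu$ is thin by (ii). This includes the Cantor--Lebesgue measures of every ratio less than $1/2$.
\end{ex}

\begin{ex}
Among the symmetric probability measures on $[-1,1]$, those with $\inf_t\int|e^{it\omega}-e^{i\omega^3}|\,d\nu=0$ form a weak$^*$ $G_\delta$ set. By Kronecker's theorem, this set contains every measure supported on $F\cup-F$ with $F$ finite and rationally independent, so it is dense. The non-atomic measures also form a dense $G_\delta$ set. By (iii), a generic symmetric measure is thin.
\end{ex}

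\section{Generators and Conjugate Variables}\label{generators}

\begin{defi}\label{conjugate}
A \emph{generating space} for $(M,\vphi)$ is a linear space $\X$ of entire elements that generates $M$ and satisfies $\X^*=\X$ and $\sigma_z(\X)=\X$ for all $z\in\C$. A \emph{conjugate variable} for $\eta\in\overline{\X\Omega}$ is a vector $\xi\in L^2(M)$ such that
\begin{equation}\label{stein}
\ip{\xi}{x_1\cdots x_k\Omega}=\sum_{j=1}^k\vphi(x_1\cdots x_{j-1})\ip{\eta}{x_j\Omega}\vphi(x_{j+1}\cdots x_k)
\end{equation}
for all $k\geq0$ and $x_1,\ldots,x_k\in\X$. A conjugate variable for $x\in\X$ means one for $x\Omega$.
\end{defi}

If $\X$ is spanned by a finite set of eigenoperators, these are the conjugate variables to the quasi-free difference quotients of \cite[Section 3.2]{Nel17}. Their existence for all $\eta$ is then equivalent to finite free Fisher information. Requiring entire elements is no restriction. Indeed, Gaussian averages along $\sigma$ turn any self-adjoint, $\sigma$-invariant space that generates $M$ into a generating space, and (\ref{stein}) is preserved.

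\begin{rem}\label{one_generator}
If $\xi$ is a conjugate variable for $\eta$, then $\Delta^{it}\xi$ is one for $\Delta^{it}\eta$. By strong approximation, $f(\log\Delta)\xi$ is one for $f(\log\Delta)\eta$ whenever $f$ is a bounded Borel function. Now let $x=x^*\in\X$ have a conjugate variable. The cyclic subspace of $x\Omega$ under $\Delta^{it}$ is $J$-invariant, since $Jx\Omega=\Delta^{1/2}x\Omega$. So if the spectral measure of $x\Omega$ has a non-zero thin restriction to a symmetric Borel set, then the corresponding part of this subspace satisfies the hypotheses of Theorem A.
\end{rem}

To treat both main theorems at once, we fix the following data until the end of Section \ref{polar}.
\begin{itemize}
\item A generating space $\X$, and the unital $*$-algebra $\P$ that it generates.
\item A continuous $\vphi$-preserving flow $\alpha$ on $M$ with $\alpha_t(\X)=\X$. The unitaries $U_t\colon a\Omega\mapsto\alpha_t(a)\Omega$ commute with $\Delta$ and $J$.
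\item A non-zero closed subspace $H\subset\overline{\X\Omega}$, invariant under $U_t$, $\Delta^{it}$ and $J$, with orthogonal projection $P$. We assume that a dense set of vectors in $H$ have conjugate variables, and that $U|_H$ has a thin spectral measure $\nu$.
\end{itemize}

Let $Q$ be the von Neumann algebra generated by the eigenoperators of $\alpha$. It is $\sigma$-invariant because $\alpha$ commutes with $\sigma$. For $a\in M$ and $\omega\in\R$, a $\sigma$-weak limit point $b$ of the Ces\`aro averages of $e^{-it\omega}\alpha_t(a)$ is an eigenoperator, and $b\Omega$ is the projection of $a\Omega$ onto the corresponding eigenspace. Hence $L^2(Q)$ is the closed span of the eigenvectors of $U$, and $U$ has non-atomic spectral measure on $L^2(M)\ominus L^2(Q)$.

\section{The Derivation and Its Kernel}\label{derivation}

\subsection{Closability}

Let $\K=L^2(M)\otimes H\otimes L^2(M)$, and write
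\[
k_\eta=\Omega\otimes\eta\otimes\Omega,\qquad \lambda(a)=a\otimes1\otimes1,\qquad\rho_\K(a)=1\otimes1\otimes\rho(a).
\]
Let $U_t^\K$ and $\Delta_\K^{it}$ be the threefold tensor products of $U_t$ and of $\Delta^{it}$. Put $J_\K(\zeta\otimes\eta\otimes\zeta')=J\zeta'\otimes J\eta\otimes J\zeta$ and $S_\K=J_\K\Delta_\K^{1/2}$.

On formal non-commutative polynomials in $\X$, define a linear map $\partial$ by $\partial1=0$ and
\[
\partial(x_1\cdots x_k)=\sum_{j=1}^k x_1\cdots x_{j-1}\Omega\otimes Px_j\Omega\otimes x_{j+1}\cdots x_k\Omega .
\]
It satisfies the Leibniz rule
\begin{equation}\label{leibniz}
\partial(pq)=\lambda(p)\partial q+\rho_\K(q)\partial p .
\end{equation}
Write $\partial q=\sum_i a_i\Omega\otimes\eta_i\otimes b_i\Omega$. Then
\[
\rho_\K(p)\partial q=\sum_i a_i\Omega\otimes\eta_i\otimes b_ip\Omega,\qquad
\lambda(p)\partial q=\sum_i\rho(a_i)p\Omega\otimes\eta_i\otimes b_i\Omega .
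\]
For fixed $q$, both expressions are bounded linear functions of $p\Omega$. We denote the second one by $R_q(p\Omega)$. The operator $R_q\colon L^2(M)\to\K$ satisfies $R_q(a\Omega)=\lambda(a)\partial q$ for all $a\in M$.

As in \cite{MSW17}, algebraic relations among the generators cause no difficulty.

\begin{lem}\label{closable}
The vector $\partial p$ depends only on $p\Omega$, and $\partial\colon\P\Omega\to\K$ is closable. The domain of $\partial^*$ is invariant under $\lambda(\P)$. The closure $\bd$ intertwines $U_t$, $\Delta^{it}$ and $J$ with $U^\K_t$, $\Delta_\K^{it}$ and $J_\K$, respectively.
\end{lem}

\begin{proof}
Let $\mathcal{D}$ be the space of $k\in\K$ for which there is a constant $C$ with $|\ip{k}{\partial p}|\leq C\|p\Omega\|$ for all formal polynomials $p$. If $\eta\in H$ has a conjugate variable $\xi$, then $\ip{k_\eta}{\partial p}=\ip{\xi}{p\Omega}$, and so $k_\eta\in\mathcal{D}$. By (\ref{leibniz}) and the two bounds above, $\mathcal{D}$ is invariant under $\lambda(q)^*$ and $\rho_\K(q)^*$ for $q\in\P$. It therefore contains $\P\Omega\otimes\eta\otimes J\P\Omega$ for a dense set of $\eta\in H$, and so it is dense. It follows that $p\Omega=0$ implies $\partial p=0$, and that $\dom\partial^*=\mathcal{D}$ is dense.

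The projection $P$ commutes with $U_t$, $\Delta$ and $J$. On monomials this gives $\partial U_t=U_t^\K\partial$, $\partial\Delta^{iz}=\Delta_\K^{iz}\partial$ for $z\in\C$, and $\partial S=S_\K\partial$. The last assertion follows.
\end{proof}

\subsection{The Leibniz rule for the closure}

\begin{lem}\label{extended}
Let $a\in M$ satisfy $a\Omega\in\dom\bd$ and $\bd(a\Omega)=gk_\eta$, where $\eta\in H$ and $g\in B(\K)$ commutes with $\rho_\K(\P)$. Then $a$ preserves $\dom\bd$, and
\[
\bd(a\zeta)=\lambda(a)\bd\zeta+g(\Omega\otimes\eta\otimes\zeta),\qquad\zeta\in\dom\bd .
\]
\end{lem}

\begin{proof}
For $q\in\P$, equation (\ref{leibniz}) reads $\partial\rho(q)=\rho_\K(q)\partial+R_q$ on $\P\Omega$. Since $R_q$ is bounded, the same identity holds for $\bd$ on $\dom\bd$. Applying it to $a\Omega$ gives
\[
\bd(aq\Omega)=g(\Omega\otimes\eta\otimes q\Omega)+\lambda(a)\partial q .
\]
This is the claim for $\zeta\in\P\Omega$, which is a core for $\bd$.
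\end{proof}

The lemma applies in particular to $x\in\X$, with $g=1$ and $\eta=Px\Omega$. Now set
\[
N=\{n\in M\colon n\Omega\in\ker\bd\},\qquad B=\bd\partial^*,
\]
and consider the polar decompositions
\[
\partial^*=VB^{1/2},\qquad\bd=B^{1/2}V^* .
\]
Here $V\colon\K\to L^2(M)$ is a partial isometry with initial space $(\ker B)^\perp$ and final space $(\ker\bd)^\perp$. By Lemma \ref{closable}, $B$ commutes with $U^\K_t$, $\Delta_\K^{it}$ and $J_\K$, and $V$ intertwines these operators with $U_t$, $\Delta^{it}$ and $J$.

\begin{lem}\label{kernel}
The set $N$ is a von Neumann subalgebra, invariant under $\sigma$ and $\alpha$, and it contains $Q$. For $n\in N$, the operator $B$ commutes with $\lambda(n)$ and $1\otimes1\otimes JnJ$, and $V$ intertwines these operators with $n$ and $JnJ$.
\end{lem}

\begin{proof}
The space $N$ is weakly closed, and it is an algebra by Lemma \ref{extended} with $g=0$. The projection onto $\ker\bd$ commutes with $U_t$, $\Delta^{it}$ and $J$, and hence with $S$. So $N$ is self-adjoint and invariant under both flows. Lemma \ref{extended} also gives $\bd u=\lambda(u)\bd$ for every unitary $u\in N$. This proves the statements about the left action, and conjugating by $J$ and $J_\K$ gives those about the right action.

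Since $\nu$ has no atoms, $U^\K$ has no eigenvectors. Thus $V^*$ annihilates every eigenvector of $U$. As $\ker V^*=\ker\bd$, we get $L^2(Q)\subset\ker\bd$, and so $Q\subset N$.
\end{proof}

\section{A Quasi-Free Family From the Polar Decomposition}\label{polar}

\subsection{The linear part of the bimodule}

Let
\[
\K_0=L^2(Q)\otimes H\otimes L^2(Q)\subset\K,\qquad \mathcal{R}=JQJ\mathbin{\bar\otimes}B(H)\mathbin{\bar\otimes}Q\subset B(\K).
\]
Elements of $\mathcal{R}$ commute with $\lambda(M)$, with $\rho_\K(\P)$, and with the projections $e_Q\otimes1\otimes1$ and $1\otimes1\otimes e_Q$. Restriction to $\K_0$ is an isomorphism of $\mathcal{R}$ onto the commutant of the $Q$-$Q$ bimodule $\K_0$.

The next lemma is the only place where we use the singularity condition in the definition of thinness.

\begin{lem}\label{reduces}
The subspace $\K_0$ reduces $B$, and $B$ is injective on $\K_0$. For every bounded real Borel function $f$, there is a unique $\tilde f\in\mathcal{R}$ that agrees with $f(B)$ on $\K_0$. The map $f\mapsto\tilde f$ is multiplicative, and $\tilde f$ commutes with $\Delta_\K^{it}$ and $J_\K$.
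\end{lem}

\begin{proof}
On $\K_0$, the spectral measure of $U^\K$ is equivalent to a countable sum of translates of $\nu$. On $\K\ominus\K_0$ it is absolutely continuous with respect to $\nu*\kappa$ for some non-atomic $\kappa$. Translates of $\kappa$ are again non-atomic, so thinness shows that every translate of $\nu$ is singular to $\nu*\kappa$. The projection onto $\K_0$ is therefore a spectral projection of $U^\K$, and it commutes with $B$.

The range of $\bd$ contains $k_{Px\Omega}$ for all $x\in\X$, and it is invariant under the left and right actions of $Q$. So its closure $(\ker B)^\perp$ contains $\K_0$.

By Lemma \ref{kernel}, $f(B)|_{\K_0}$ commutes with both actions of $Q$, so it extends uniquely to an element of $\mathcal{R}$. The remaining claims follow from uniqueness, since $\Delta_\K^{it}$ and $J_\K$ normalize $\mathcal{R}$, preserve $\K_0$, and commute with $B$.
\end{proof}

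For $m\geq1$, let $e_m,g_m,h_m\in\mathcal{R}$ correspond to the functions $1$, $t^{1/2}$ and $t^{-1/2}$ on $[1/m,m]$, each extended by zero. Then $h_mg_m=e_m$. For $k\in\K_0$ we have $e_mk\to k$, and
\begin{equation}\label{cutoff}
h_mk\in\dom\partial^*,\qquad \partial^*h_mk=Ve_mk\in\dom\bd,\qquad\bd Ve_mk=g_mk .
\end{equation}

\subsection{Boundedness}

So far $V$ only produces vectors in $L^2(M)$. We now show that many of them are bounded. Call $k\in\K_0$ \emph{$c$-bounded} if $k\in\dom S_\K^*$ and
\[
\|\lambda(a)k\|\leq c\|a\Omega\|,\qquad\|\lambda(a)S_\K^*k\|\leq c\|a\Omega\|\qquad\forall a\in Q .
\]
This condition is symmetric in $k$ and $S_\K^*k$.

\begin{prop}\label{bounded}
If $k\in\K_0$ is $c$-bounded, then each of the vectors $Ve_mk$ and $Vk$ has the form $x'\Omega$ with $x'\in M'$ and $\|x'\|\leq2c$.
\end{prop}

\begin{proof}
Fix $m$ and write $e=e_m$, $h=h_m$. The first leg of $k$ lies in $L^2(Q)$, so for all $a\in M$,
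\[
\|\lambda(a)k\|^2=\ip{k}{\lambda(E_Q(a^*a))k}\leq c^2\|a\Omega\|^2 .
\]
Thus $T\colon a\Omega\mapsto\lambda(a)k$ extends to an operator $L^2(M)\to\K$ with $\|T\|\leq c$. It satisfies
\[
Ta=\lambda(a)T,\qquad Te_Q=(e_Q\otimes1\otimes1)T,\qquad T=(1\otimes1\otimes e_Q)T .
\]
Define
\[
D=T^*h\bd\quad\text{on }\dom\bd,\qquad r=\partial^*hT\quad\text{on }\P\Omega .
\]
The operator $r$ is well defined because $hTp\Omega=\lambda(p)hk\in\dom\partial^*$, by (\ref{cutoff}) and Lemma \ref{closable}. We have $\ip{\zeta}{rp\Omega}=\ip{D\zeta}{p\Omega}$ for $\zeta\in\dom\bd$ and $p\in\P$. By Lemma \ref{kernel}, $D$ vanishes on $L^2(Q)$, and so the range of $r$ is orthogonal to $L^2(Q)$.

We first show that $\|r\|\leq c$. For $x\in\X$, Lemma \ref{extended} gives
\[
Dx=xD+\Gamma_x\quad\text{on }\dom\bd,\qquad\text{where}\quad\Gamma_x\zeta=T^*h(\Omega\otimes Px\Omega\otimes\zeta).
\]
The operator $\Gamma_x$ is bounded. Since $h$ commutes with $e_Q\otimes1\otimes1$ and $1\otimes1\otimes e_Q$, the properties of $T$ give $\Gamma_x=e_Q\Gamma_xe_Q$. Taking adjoints in the relation for $x^*$ yields
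\[
rx=xr-\Gamma_{x^*}^*\quad\text{on }\P\Omega .
\]
We know that $r\Omega=Vek\in\dom\bd$, that $x$ preserves $\dom\bd$, and that $\ran\Gamma_{x^*}^*\subset L^2(Q)\subset\dom\bd$. By induction on the degree, $r$ maps $\P\Omega$ into $\dom\bd$. Moreover, on $\P\Omega$,
\[
Drx=xDr+\Gamma_xr-D\Gamma_{x^*}^*=xDr .
\]
By (\ref{cutoff}) we have $Dr\Omega=T^*ek$. Hence $Drp\Omega=pT^*ek=T^*eTp\Omega$ for all $p\in\P$, and
\[
\|rp\Omega\|^2=\ip{Drp\Omega}{p\Omega}=\|eTp\Omega\|^2\leq c^2\|p\Omega\|^2 .
\]

Let $r'$ be the operator constructed in the same way from $k'=S_\K^*k$, so that $\|r'\|\leq c$. For $p,q\in\P$, checking on simple tensors shows that $\rho_\K(q)\partial(p^*)=S_\K\lambda(q^*)\partial p$. Also $S_\K^*hk=hk'$ by Lemma \ref{reduces}. Using (\ref{cutoff}) and (\ref{leibniz}), we compute
\begin{align*}
\ip{q\Omega}{pVek}&=\ip{\partial(p^*q)}{hk}\\
&=\ip{\partial q}{\lambda(p)hk}+\ip{S_\K\lambda(q^*)\partial p}{hk}\\
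&=\ip{q\Omega}{rp\Omega}+\ip{\lambda(q)hk'}{\partial p}\\
&=\ip{q\Omega}{rp\Omega}+\ip{r'q\Omega}{p\Omega}.
\end{align*}
Therefore $\|pVek\|\leq2c\|p\Omega\|$. Letting $m\to\infty$ gives the same bound for $Vk$. In either case, multiplication of the vector by $p$ defines a bounded operator of $p\Omega$ that commutes with $\P$. This operator is the required element of $M'$.
\end{proof}

\subsection{Freeness and generation}

Let $\eta\in H\cap\dom S$. Since $S_\K^*k_{J\eta}=k_{\Delta^{1/2}\eta}$, the vector $k_{J\eta}$ is $c$-bounded with $c=\max\{\|\eta\|,\|\Delta^{1/2}\eta\|\}$. Apply Proposition \ref{bounded} and conjugate by $J$. We obtain elements $s_m(\eta),s(\eta)\in M$ of norm at most $2c$ such that
\[
s_m(\eta)\Omega=Ve_mk_\eta,\qquad s(\eta)\Omega=Vk_\eta .
\]
Since $\Omega$ is separating, $s_m(\eta)\to s(\eta)$ strongly. The intertwining properties of $V$ give
\[
s(\eta)^*=s(S\eta),\qquad\sigma_t(s(\eta))=s(\Delta^{it}\eta),\qquad\alpha_t(s(\eta))=s(U_t\eta).
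\]

\begin{thm}\label{splitting}
The map $n\mapsto n$, $W(\eta)\mapsto s(\eta)$ extends to a state-preserving isomorphism
\[
(N,\vphi|_N)*(\Gamma(H),\vphi_H)\cong(M,\vphi).
\]
If $Q=\C$, then every $x\in\X$ has the form $x=n+s(\eta)$ with $n\in N$ and $\eta\in H\cap\dom S$.
\end{thm}

\begin{proof}
We first verify (\ref{wick}). Consider a word $w=n_0s_m(\eta_1)n_1\cdots s_m(\eta_k)n_k$ with $n_i\in N$. By (\ref{cutoff}), Lemma \ref{extended} applies to $s_m(\eta_j)$ with $g=g_m$, and it applies to $n_i$ with $g=0$. Since $g_m$ commutes with $\lambda(M)$, we get $w\Omega\in\dom\bd$ and
\[
\bd(w\Omega)=\sum_{j=1}^kg_m(w_j'\Omega\otimes\eta_j\otimes w_j''\Omega).
\]
Consequently,
\[
\vphi(s_m(\eta)^*w)=\ip{\partial^*h_mk_\eta}{w\Omega}=\sum_{j=1}^k\ip{e_mk_\eta}{w_j'\Omega\otimes\eta_j\otimes w_j''\Omega}.
\]
As $m\to\infty$, the words converge strongly and $e_mk_\eta\to k_\eta$, so we obtain (\ref{wick}). By Lemma \ref{recognition}, the von Neumann algebra $M_1$ generated by $N$ and the $s(\eta)$ is the claimed free product. Note that $M_1$ is $\sigma$-invariant.

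It remains to show that $M_1$ contains every $x\in\X$. Put $k=V^*x\Omega\in(\ker B)^\perp$. Then $B^{1/2}k=\bd(x\Omega)=k_{Px\Omega}$ lies in $\K_0$. Since $\K_0$ reduces $B$, it follows that $k\in\K_0$.

Let $x'=JxJ\in M'$. Then $J_\K k=V^*x'\Omega$ and $S_\K^*J_\K k=V^*x'^*\Omega$. For $a\in Q$, Lemma \ref{kernel} gives
\[
\|\lambda(a)V^*x'\Omega\|=\|V^*x'a\Omega\|\leq\|x\|\,\|a\Omega\|,
\]
and likewise for $x'^*$. So $J_\K k$ is $\|x\|$-bounded. By Proposition \ref{bounded}, $Vk=y\Omega$ for some $y\in M$. Now $(x-y)\Omega=(1-VV^*)x\Omega$ lies in $\ker\bd$, and so $x-y\in N$.

The vectors $k_\eta$ generate $\K_0$ as a $Q$-$Q$ bimodule, and $V$ is $Q$-bimodular. Hence $y\Omega\in V\K_0\subset L^2(M_1)$, which gives $y\in M_1$. Thus $x\in M_1$, and $M_1=M$.

Finally, if $Q=\C$, then $k=k_\eta$ for some $\eta\in H$. Since $k\in\dom S_\K$, we have $\eta\in\dom S$ and $y=s(\eta)$.
\end{proof}

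\section{Main Results}\label{main}

We now deduce the two main theorems and record some consequences.

\begin{cthm}{A}
Let $M$ be a von Neumann algebra with a faithful normal state $\vphi$ and a generating space $\X$. Let $H\subset\overline{\X\Omega}$ be a non-zero closed subspace, invariant under $\Delta^{it}$ and $J$, on which $\log\Delta$ has a thin spectral measure. If a dense set of vectors in $H$ have conjugate variables, then there is a $\sigma^\vphi$-invariant von Neumann subalgebra $N\subset M$ such that
\[
(M,\vphi)\cong (N,\vphi|_N)*(\Gamma(H),\vphi_H).
\]
In particular, $M$ is a full, prime factor of type $\mathrm{III}_1$ and has no Cartan subalgebra.
\end{cthm}

\begin{proof}
The decomposition is Theorem \ref{splitting} for the flow $\alpha=\sigma$. Since the spectral measure of $H$ has no atoms, we can write $H=H'\oplus H''$ with non-zero spectral subspaces that come from disjoint symmetric sets. Then $M$ is the free product of the two diffuse algebras $N*\Gamma(H')$ and $\Gamma(H'')$.

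A free product of two diffuse von Neumann algebras is a full factor, not of type $\mathrm{III}_0$, and its $T$-invariant consists of those $t$ for which both modular automorphisms are trivial \cite{Ued11}. It is prime \cite{CH10,Ued11} and has no Cartan subalgebra \cite{BHR14}. Here $\Delta^{it}\neq1$ on $H$ for all $t\neq0$. So $T(M)=\{0\}$, and $M$ is of type $\mathrm{III}_1$.
\end{proof}

The algebra $N$ contains every $x\in\X$ with $x\Omega\perp H$. If $\ker\bd=\C\Omega$, for instance because $\partial$ satisfies a Poincar\'e inequality, then $M$ is itself the free Araki--Woods factor $\Gamma(H)$.

\begin{cor}\label{characterization}
Let $\pi$ be a non-zero orthogonal representation of $\R$ with a thin spectral measure. The following are equivalent for $(M,\vphi)$.
\begin{enumerate}
\item[(i)] There are a generating space $\X$ and a closed subspace $H\subset\overline{\X\Omega}$, invariant under $\Delta^{it}$ and $J$, such that a dense set of vectors in $H$ have conjugate variables and $\Delta^{it}$ on the $J$-fixed vectors of $H$ is equivalent to $\pi$.
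\item[(ii)] $(M,\vphi)$ is a free product in which one factor is the free Araki--Woods factor of $\pi$ with its free quasi-free state.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem A gives (i)$\Rightarrow$(ii). Conversely, suppose $M=N*\Gamma(H)$. Let $\X$ be spanned by the entire elements of $N$ and the operators $W(\eta)$ with $\eta\in H$ entire. By (\ref{wick}), each such $\eta$ is its own conjugate variable.
\end{proof}

The standard way to produce conjugate variables is to add free noise. When the spectrum has a thin part, the resulting algebra always splits.

\begin{cor}
Let $\X_0$ be a generating space of centered elements for $(M_0,\vphi_0)$, and put $H_0=\overline{\X_0\Omega}$. Suppose that the modular spectral measure of $H_0$ has a non-zero thin restriction to a symmetric Borel set. Then for every $\epsilon>0$, the von Neumann algebra generated in $M_0*\Gamma(H_0)$ by
\[
\tilde x=x+\epsilon W(x\Omega),\qquad x\in\X_0,
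\]
has a free Araki--Woods factor of type $\mathrm{III}_1$ as a free factor.
\end{cor}

\begin{proof}
The elements $\tilde x$ form a generating space for the $\sigma$-invariant algebra $M$ that they generate. We have $\ip{\tilde x\Omega}{\tilde y\Omega}=(1+\epsilon^2)\ip{x\Omega}{y\Omega}$. By (\ref{wick}), the projection of $\epsilon^{-1}(1+\epsilon^2)W(x\Omega)\Omega$ onto $L^2(M)$ is a conjugate variable for $\tilde x$. This depends boundedly on $\tilde x\Omega$, so every vector in the closure of the generating space has a conjugate variable. Now apply Theorem A to the thin spectral subspace.
\end{proof}

The $q$-Araki--Woods algebras \cite{Hia03} of finite-dimensional representations have conjugate variables for all $-1<q<1$ \cite{KSW23}. For thin representations this fails completely.

\begin{cor}
Let $M$ be the $q$-Araki--Woods algebra of a representation with a thin spectral measure $\nu$, and let $\X$ be the space of fields of entire vectors. If $q\neq0$, then no non-zero self-adjoint element of $\X$ has a conjugate variable.
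\end{cor}

\begin{proof}
Suppose one does. By Remark \ref{one_generator} and Theorem \ref{splitting}, $M$ contains a non-zero centered semicircular element $s$ such that the spectral measure of $s\Omega$ is absolutely continuous with respect to $\nu$. The $k$-particle space has spectral measure $\nu^{*k}$, which is singular to $\nu$ for $k\geq2$. So $s\Omega$ lies in the one-particle space, and $s$ is a $q$-Gaussian field. Hence
\[
2\vphi(s^2)^2=\vphi(s^4)=(2+q)\vphi(s^2)^2,
\]
and $q=0$.
\end{proof}

In the tracial theorem, conjugate variables are taken with respect to the generating space $\X=\operatorname{span}\{x_t\colon t\in\R\}$. The spectral measure of $x$ is the measure whose Fourier transform is $t\mapsto\tau(xx_t)$.

\begin{cthm}{B}
Let $\alpha$ be a trace-preserving flow on a tracial von Neumann algebra $(M,\tau)$. Suppose that $M$ is generated by the process $x_t=\alpha_t(x)$, where $x=x^*\neq0$ has a conjugate variable and a thin spectral measure. Then $M\cong N*L(\mathbb{F}_\infty)$, and $\alpha$ is the free product of a flow on $N$ with a free Bogoliubov flow. If $\alpha$ is weakly mixing, then $x_t=n_t+s_t$ with $n_t\in N$, where $(s_t)_{t\in\R}$ is a stationary semicircular process in $M$ that generates the second free factor.
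\end{cthm}

\begin{proof}
Let $H=\overline{\X\Omega}$. If $\xi$ is a conjugate variable for $x$, then $U_t\xi$ is one for $x_t$. So the hypotheses of Section \ref{generators} hold, with $\Delta=1$ and $\dim H=\infty$. Theorem \ref{splitting} gives $M=N*\Gamma(H)$ with $\Gamma(H)\cong L(\mathbb{F}_\infty)$. The flow preserves $N$ and satisfies $\alpha_t(s(\eta))=s(U_t\eta)$.

If $\alpha$ is weakly mixing, then $Q=\C$ and $x=n+s(\eta)$. By the proof of Theorem \ref{splitting}, $k_\eta=V^*x\Omega$. This vector is fixed by $J_\K$, so $s(\eta)$ is self-adjoint. We also have $B^{1/2}k_\eta=k_{x\Omega}$. Since $B$ commutes with $U^\K$ and $x\Omega$ is cyclic for $U|_H$, the vector $\eta$ is cyclic as well. Thus $s_t=s(U_t\eta)$ is a stationary semicircular process that generates $\Gamma(H)$, and $x_t=\alpha_t(n)+s_t$.
\end{proof}

\end{document}
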